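\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{{\mathbb{R}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\dd{{\mathbf{d}}}
\newcommand\eps{{\varepsilon}}
\newcommand\tr{\operatorname{trace}}
\newcommand\diag{\operatorname{diag}}
\newcommand\Id{\operatorname{Id}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gaussian coupling of eigenvectors]{Random matrices: Gaussian coupling of almost linearly many eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any $n/\log^C n$ eigenvectors of an $n\times n$ real Wigner matrix, with all of their coordinates, can be coupled to independent gaussian vectors so that the largest entrywise error tends to zero. The matrix entries may be discrete, no moment matching is assumed, and the eigenvectors may lie anywhere in the spectrum. For these matrices this proves the coupling part of a conjecture of Tao and Vu, up to the exponent of the logarithm.

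When the error is measured in mean square we find the exact range. Any $o(n)$ eigenvectors are asymptotically Haar distributed, and a positive proportion of them need not be.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a real symmetric $n\times n$ matrix, and let $u_1,\dots,u_n$ be orthonormal eigenvectors, listed in increasing order of the eigenvalues. To remove the ambiguity in this choice, we select the basis by any measurable rule and then multiply each vector by an independent random sign. Put $y_j:=\sqrt n\,u_j$. For a set $I\subset\{1,\dots,n\}$ of $k\ge1$ indices, we form the $n\times k$ matrix
$$Y_I(M):=(y_i)_{i\in I}.$$
We ask how large $k$ can be if $Y_I(M)$ is to resemble an $n\times k$ matrix $Z$ of independent $N(0,1)$ variables.

{\it Notation.} The dimension $n$ is always large. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_1,\|\cdot\|_\infty$ for the entrywise norms. The symbol $\langle\cdot,\cdot\rangle$ is the entrywise inner product, and $\langle x\rangle:=(1+x^2)^{1/2}$. A quantity is \emph{negligible} if it is $O_C(n^{-C})$ for every $C$. An event has \emph{overwhelming probability} if its complement has negligible probability.

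\begin{definition}[Wigner matrices]
A \emph{Wigner matrix} is a real symmetric matrix $M=(\xi_{bc})$ whose entries with $b\le c$ are independent and centered. The off-diagonal entries have a common law of variance one, and the diagonal entries have a common law. These laws may depend on $n$. We say that $M$ obeys \emph{Condition} {\bf C0} if $\P(|\xi_{bc}|\ge t^C)\le e^{-t}$ for all $t\ge C'$, with $C,C'$ fixed.
\end{definition}

Throughout, $W$ is a matrix from the Gaussian orthogonal ensemble (GOE), with variance $1$ off the diagonal and $2$ on it, independent of everything else. Its eigenbasis is Haar distributed, so the following result applies.

\begin{theorem}[Jiang \cite{Jiang}]\label{jiang}
If $k=o(n/\log n)$, then $Y_I(W)$ and $Z$ can be coupled so that $\|Y_I(W)-Z\|_\infty\to0$ in probability.
\end{theorem}

Tao and Vu \cite{TV} conjectured that the same coupling exists for $k\times k$ minors of the eigenbasis of a general Wigner matrix. They proved this for $k=O(1)$ when the entries match the GOE to fourth order, and obtained a weaker form of convergence for $k\le n^\delta$; see also Knowles and Yin \cite{KY}. For boundedly many coefficients, the matching hypothesis was removed by Bourgade and Yau \cite{BY}, Marcinek and Yau \cite{MY}, and Benigni and Lopatto \cite{BL}.

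The closest earlier result that we know is also in \cite{BL}. It assumes smooth entry densities, allows unequal variances, and uses smooth test functions. It gives joint normality for $n^{1/4-\eps}$ coordinates of one eigenvector, for one coordinate of $n^{1/2-\eps}$ eigenvectors, and for square minors of size $n^{1/6-\eps}$. Some particular statistics of whole eigenvectors are also known to be universal, such as quadratic forms \cite{CES} and the largest entry \cite{BBS,BL,Osman}.

\subsection{Main results}

We measure the distance between the laws of two random arrays by
$$\dd(X,X'):=\inf\E\min(1,\|X-X'\|_\infty),$$
the infimum being over all couplings.

\begin{theorem}[Entrywise coupling]\label{main}
There are absolute constants $C,c>0$ with the following property. If $M$ is a Wigner matrix whose entries are bounded by $K\ge1$, and $I$ is any set of $k$ indices, then
$$\dd(Y_I(M),Z)\le (K\log n)^C(k/n)^c.$$
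\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a Wigner matrix. There is a coupling with $\|Y_I(M)-Z\|_\infty\to0$ in probability, uniformly in $I$, in each of the following cases.
\begin{enumerate}
\item[(i)] Condition {\bf C0} holds and $k\le n/\log^Cn$, where $C$ depends only on the constants in that condition.
\item[(ii)] For some fixed $\delta>0$ one has $k\le n^{1-\delta}$ and $\E|\xi_{bc}|^{C_0}=O(1)$, where $C_0$ is large depending on $\delta$.
\end{enumerate}
\end{corollary}

Part (i) covers random symmetric sign matrices, for example. If we only ask for the error to be small on average, the logarithms disappear, and the resulting range cannot be enlarged.

\begin{theorem}[Mean square coupling]\label{ms}
Let $M$ be a Wigner matrix whose entry laws are subgaussian and independent of $n$.
\begin{enumerate}
\item[(i)] If $k=o(n)$, there is a coupling with $\E\|Y_I(M)-Z\|_F^2=o(nk)$, uniformly in $I$. Hence the same is true with $Y_I(W)$ in place of $Z$.
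\item[(ii)] Suppose that $\xi_{12}$ is not gaussian, and let $I=\{1,\dots,\lfloor\alpha n\rfloor\}$ with $0<\alpha\le1$ fixed. Then there is $c>0$ such that $\E\|Y_I(M)-Y_I(W)\|_F^2\ge cnk$ for every coupling.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not reach the entrywise range $k=o(n/\log n)$ conjectured in \cite{TV}, since our exponent $C$ exceeds one. The conjecture also includes complex entries, entries with different laws, and a deterministic rule for the signs. These variants are not treated here. On the other hand, it concerns only $k$ coordinates of each eigenvector, and we control all $n$.
\end{remark}

Theorem \ref{main} rests on two technical results. Except in Section \ref{ms-sec} and the proof of Corollary \ref{cor}, we assume $|\xi_{bc}|\le K$ and write
$$A:=\sqrt n\,M,\qquad L:=K\log n,\qquad\theta:=k/n.$$
The eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $A$ have spacing of order one in the bulk. We write $X\lesssim Y$ for $|X|\le L^{O(1)}Y$. We may assume that $\theta\le L^{-C}$ for a large constant $C$, as otherwise Theorem \ref{main} is trivial. In particular $L\le n^{1/C}$.

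\begin{theorem}[Adding a small gaussian component]\label{smooth}
If $\theta^{1/8}\le\eps\le L^{-C}$ with $C$ a large absolute constant, then for some $g\in[\eps,2\eps]$,
$$\dd\big(Y_I(A),Y_I(A+gW)\big)\lesssim\eps.$$
\end{theorem}

The second result uses a smooth substitute for $\lambda_i$, in the spirit of \cite{LLM}. Fix a nondecreasing $\chi$ that vanishes on $(-\infty,1/3]$, equals one on $[2/3,\infty)$, and satisfies $|\chi^{(m)}|\le(Cm^2)^m$. Set
$$N_A(E):=\sum_j\chi(E-\lambda_j),\qquad E_i(A):=\int_\R\big(\chi(i-N_A(E))-1_{E<0}\big)\,dE.$$
Since $N_A$ is continuous and nondecreasing,
\begin{equation}\label{Ei}
\lambda_i\le E_i(A)\le\lambda_i+1,\qquad i-\tfrac23\le N_A(E_i(A))\le i-\tfrac13.
\end{equation}

\begin{theorem}[Approximate rotation invariance]\label{invar}
Let $\theta^c\le\eps\le1/L$ with $c>0$ a small absolute constant. Let $O$ be Haar distributed on $SO(n)$ and independent of $A$. Then $A$ can be coupled with a matrix $A'$ having the law of $OAO^T$ so that, with probability $1-O(\eps)$,
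\begin{equation}\label{match}
n\,\big\|f(A-E_i(A))-f(A'-E_i(A'))\big\|_\infty\lesssim\eps
\end{equation}
for all $i\in I$ and all $1$-Lipschitz $f$ supported in $[-4,4]$.
\end{theorem}

In Section \ref{main-sec} we deduce Theorem \ref{main} from these two statements. Theorem \ref{invar} is proved in Section \ref{invar-sec}, Theorem \ref{smooth} in Section \ref{smooth-sec}, and Theorem \ref{ms} in Section \ref{ms-sec}. The proofs use neither a four moment comparison nor the relaxation of Dyson Brownian motion.

\section{Proof of Theorem \ref{main}}\label{main-sec}

A \emph{test function} is a smooth $\phi$ with bounded derivatives such that $0\le\phi\le1$ and $\|\nabla\phi\|_1\le1$. By Kantorovich duality, $\dd(X,X')$ is the supremum of $\E\phi(X)-\E\phi(X')$ over test functions.

\subsection{Regular matrices}

Call a list $\lambda_1\le\dots\le\lambda_n$ \emph{spread} if $|\lambda_j|\lesssim n$ and there is an integer $J\lesssim1$ with $\lambda_{j+J}-\lambda_j\ge1$ for all $j$. For such a list,
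\begin{equation}\label{sum}
\sum_j\frac1{|\lambda_j-E|+t}\lesssim\frac1t\qquad(E\in\R,\ 0<t\le1).
\end{equation}
A symmetric matrix is \emph{regular} if its eigenvalues are spread and $\|y_j\|_\infty\lesssim1$ for all $j$. The exponents of $L$ in these definitions are always absolute constants. The next lemma is standard (compare \cite{ESY,TVedge}); we include a proof because of the dependence on $K$.

\begin{lemma}\label{reg}
With overwhelming probability, the following matrices are all regular: $A$, its principal minors of size $n-1$, and every matrix obtained from $A$ by changing one of the $\xi_{bc}=\xi_{cb}$ to another value in $[-K,K]$.
\end{lemma}

\begin{proof}
By a net argument $\|A\|\le(R-2)n$ with overwhelming probability, for some $R=O(K)$. Let $G=(A/n-z)^{-1}$ and $s=n^{-1}\tr G$, where $|z|\le R$ and $L^C/n\le\Im z\le1$. The Schur complement formula, interlacing and the Hanson--Wright inequality give, with overwhelming probability and for all $a,z$,
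$$|G_{aa}^{-1}+z+s|\lesssim\big((1+|s|)/(n\Im z)\big)^{1/2}.$$
If $C$ is large and $|z+s|\ge1/(10R)$, it follows that $|(z+s)G_{aa}+1|\le1/2$, and so $|s||z+s|\ge1/2$. Thus $|z+s|$ never equals $1/(10R)$. It is at least one when $\Im z=1$, so by continuity $|G_{aa}|\lesssim1$ throughout. Taking imaginary parts gives
$$\sum_{j:|\lambda_j-E|\le1}y_j(a)^2\lesssim1,$$
and averaging over $a$ shows that $A$ is regular. The minors are treated in the same way.

For regular $A$, the entries of $(A-E-\sqrt{-1})^{-1}$ are $\lesssim1/n$ by \eqref{sum}. By the Neumann series this remains true when a symmetric pair of entries of $A$ changes by $O(K\sqrt n)$. Regularity follows as before.
\end{proof}

\subsection{Two perturbation lemmas}

Let $\Lambda=\diag(\lambda_j)$ have spread entries, and let $n^{-1/2}\le g\le L^{-C}$ with $C$ large. Put $d_{jl}:=|\lambda_j-\lambda_l|+g$.

\begin{lemma}\label{pert}
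If $R$ is symmetric and $\|R\|_\infty\lesssim g$, then the ordered eigenvalues $\mu_j$ and unit eigenvectors $v_j$ of $\Lambda+R$ satisfy
$$\|v_j\|_1\lesssim1,\qquad|\mu_j-\lambda_j|\lesssim g,\qquad|v_j(l)|\lesssim g/d_{jl}.$$
\end{lemma}

\begin{proof}
The eigenvalue equation gives $|\mu_j-\lambda_l||v_j(l)|\lesssim g\|v_j\|_1$. Summing over the $l$ with $|\lambda_l-\mu_j|\ge1$, we find $\|v_j\|_1\lesssim1+g\|v_j\|_1$. This is the first claim. Applied to $\Lambda+tR$ for $0\le t\le1$, it shows that each eigenvalue moves at speed $\lesssim g$. This is the second claim, and the third now follows from the eigenvalue equation.
\end{proof}

The eigenvectors are unstable where two eigenvalues nearly coincide. After adding $gW$, however, their law is stable.

\begin{lemma}[Stability]\label{stab}
Let $\phi$ be a test function and $Y$ an $n\times n$ matrix with $\|Y\|_\infty\lesssim1$. For symmetric $B$, let $\Psi_Y(B):=\E\phi((Yv_i)_{i\in I})$, where the $v_i$ are the randomly signed unit eigenvectors of $B+gW$. If $\|B-\Lambda\|_\infty\lesssim g$, then the derivative in any symmetric direction $D$ satisfies
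\begin{equation}\label{stab-eq}
|\partial_D\Psi_Y(B)|\lesssim\max_{i\in I}\sum_{p,q}\frac{g\,|D_{pq}-\delta_{pq}D_{ii}|}{d_{ip}d_{iq}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\E_v$ be expectation conditional on $v_1,\dots,v_n$. The conditional density of the ordered eigenvalues $\mu_j$ of $B+gW$ is proportional to
$$\prod_{j<l}(\mu_l-\mu_j)\prod_l\exp\big(-(\mu_l-v_l^TBv_l)^2/4g^2\big).$$
It vanishes linearly when two eigenvalues meet, and $\mu_l-v_l^TBv_l=g\,v_l^TWv_l$. Write $\delta=\mu_{i+1}-\mu_i$. Integration by parts along $\delta^{-1/2}\sum_{l>i}\partial_{\mu_l}$ gives $\E\delta^{-3/2}\le ng^{-1}\E(\delta^{-1/2}\|W\|)$. By H\"older's inequality,
\begin{equation}\label{ui}
\E\delta^{-3/2}\le n^{O(1)}.
\end{equation}

Next let $i'>i$ be the first index such that $i'=n$ or $\lambda_{i'+1}-\lambda_{i'}\ge1/J$. Then $i'\le i+J$. Integration by parts along $\sum_{i<l\le i'}\partial_{\mu_l}$ gives
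$$\E_v\sum_{j\le i<l\le i'}\frac1{\mu_l-\mu_j}=\E_v\Big(\sum_{i<l\le i'<j}\frac1{\mu_j-\mu_l}+\sum_{i<l\le i'}\frac{v_l^TWv_l}{2g}\Big).$$
When $\|W\|_\infty\le\log n$, the expression in parentheses is $\lesssim1/g$ by Lemma \ref{pert} and \eqref{sum}. The complementary event contributes a term of negligible mean, by \eqref{ui}. So $\E_v\delta^{-1}\lesssim1/g$ up to such a term. Using Lemma \ref{pert} directly when $d_{ij}/g$ exceeds a large power of $L$, we conclude that
\begin{equation}\label{cond}
\E_v|\mu_i-\mu_j|^{-1}\lesssim1/d_{ij}\qquad(j\ne i),
\end{equation}
again up to a term of negligible mean.

First order perturbation theory, justified by \eqref{ui}, gives
$$\partial_D\Psi_Y(B)=\E\sum_{a}\sum_{i\in I}\partial_{ai}\phi\sum_{j\ne i}\frac{(Yv_j)(a)\;v_j^T(D-D_{ii}\Id)v_i}{\mu_i-\mu_j}.$$
Only the denominators depend on the eigenvalues, so we may take absolute values and apply \eqref{cond}. With overwhelming probability, Lemma \ref{pert} gives $\|Yv_j\|_\infty\lesssim1$, $|v_i(q)|\lesssim g/d_{iq}$, and
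$$\sum_j\frac{|v_j(p)|}{d_{ij}}\lesssim\sum_j\frac g{d_{ij}d_{jp}}\le\frac1{d_{ip}}\sum_j\Big(\frac g{d_{ij}}+\frac g{d_{jp}}\Big)\lesssim\frac1{d_{ip}}.$$
Since $\|\nabla\phi\|_1\le1$, this proves \eqref{stab-eq}. The negligible terms are absorbed because $g/(d_{ip}d_{iq})\ge n^{-O(1)}$.
\end{proof}

\subsection{Conclusion of the argument}

Take $\eps$ to be a small fixed power of $\theta$, and take $g$ from Theorem \ref{smooth}. Apply Theorem \ref{invar} with $\eps^2$ in place of $\eps$. The matrix $A'$ has a Haar eigenbasis, so both $A$ and $A'$ are regular with overwhelming probability. Fix regular $A,A'$ satisfying \eqref{match} with $\eps^2$. We claim that, with respect to $W$ and the signs,
\begin{equation}\label{claim}
\dd\big(Y_I(A+gW),Y_I(A'+gW)\big)\lesssim\eps.
\end{equation}
Quantities attached to $A'$ will carry a prime.

We first match the eigenvalues. Fix $i\in I$, and put $x_j=\lambda_j-E_i$ and $x_j'=\lambda_j'-E_i'$. Let $\rho=L^C\eps^2$ with $C$ large. For $|t|\le7/2$, let $r_t$ equal $1$ to the left of $t$, equal $0$ to the right of $t+\rho$, and be linear in between. Apply \eqref{match} to a multiple of $r_t(x)-\chi(-x)$, take traces, and use \eqref{Ei}. This gives $|\sum_jr_t(x_j)-\sum_jr_t(x_j')|<1$. Hence
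$$\#\{j:x_j\le t\}\le\#\{j:x_j'<t+\rho\},$$
and likewise with the two lists exchanged. It follows that
\begin{equation}\label{evals}
|x_j-x_j'|\le\rho\quad\hbox{whenever }\min(|x_j|,|x_j'|)\le3.
\end{equation}

We next match the eigenvectors. Divide the indices into clusters by cutting at every gap of $A$ of size at least $1/J$. A cluster has at most $J$ elements, and its eigenvalues lie within distance one of each other. Let $\mathcal C$ be a cluster containing some $i\in I$, and let $P,P'$ be the spectral projections of $A,A'$ for the indices in $\mathcal C$. By \eqref{evals}, there is a single function $f$, supported in $[-3,3]$ and with Lipschitz constant $\lesssim1$, such that $P=f(A-E_i)$ and $P'=f(A'-E_i')$.

By \eqref{match}, $\|P'y_j-y_j\|_\infty\lesssim\eps^2$ for $j\in\mathcal C$. Orthogonalizing, we obtain an orthogonal basis $(y_j'')_{j\in\mathcal C}$ of the range of $P'$ with $\|y_j''\|=\sqrt n$ and $\|y_j''-y_j\|_\infty\lesssim\eps^2$. For clusters that miss $I$, put $y_j''=y_j'$. Let $Y=(y_j)$ and $Y''=(y_j'')$. By \eqref{match} for $xf(x)$, together with \eqref{evals}, the matrix of $A'$ in this basis is $\Lambda'+R$ with $\|R\|_\infty\lesssim\eps^2$.

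To prove \eqref{claim} we must therefore compare $\Psi_{Y''}(\Lambda'+R)$ with $\Psi_Y(\Lambda)$. By \eqref{stab-eq} and \eqref{sum}, removing $R$ costs $\lesssim\eps^2/g$. We then move along the path $(1-s)\Lambda'+s\Lambda$, whose entries stay spread. Here $D=\Lambda-\Lambda'$. If $p$ is in the cluster of $i$, then $|D_{pp}-D_{ii}|\le2\rho$. Otherwise $d_{ip}\ge1/(2J)$ along the path, and
$$|D_{pp}-D_{ii}|\lesssim d_{ip}\min\Big(n,\frac1{s(1-s)}\Big).$$
Integrating \eqref{stab-eq} in $s$ gives a cost $\lesssim\eps^2/g+g$. Finally, replacing $Y''$ by $Y$ costs $\lesssim\eps^2+g$. Indeed, by Lemma \ref{pert} the coordinates of $v_i$ outside the cluster of $i$ have total size $\lesssim g$. This proves \eqref{claim}.

When $A'$ is random, $Y_I(A'+gW)$ has the law of $Y_I(W)$. So \eqref{claim} and Theorem \ref{smooth} give $\dd(Y_I(M),Y_I(W))\lesssim\eps$. It remains to write $Z=Y_0R_0$, where $R_0=(Z^TZ/n)^{1/2}$. The factor $Y_0$ has the law of $Y_I(W)$ and is independent of $R_0$. With overwhelming probability $\|R_0-\Id\|\lesssim\sqrt\theta$. Given such an $R_0$, each column of $Z-Y_0$ is uniform on a sphere of radius $\lesssim\sqrt{n\theta}$. Hence $\dd(Y_I(W),Z)\lesssim\sqrt\theta$, and Theorem \ref{main} follows. \qed

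\begin{proof}[Proof of Corollary \ref{cor}]
Let $\xi$ be an entry, with variance $v\le K^2/2$, and put $b=\E\xi^21_{|\xi|>K}$. With probability $p=b/(K^2-v+b)$ replace $\xi$ by $\pm K$, and otherwise replace it by $\xi1_{|\xi|\le K}$. This preserves the second moment. Since $|\E\xi1_{|\xi|\le K}|\le b/K\le pK$, the sign can be biased so that the mean stays zero. The entry changes with probability at most $3b/K^2$. Take $K=\log^{O(1)}n$ in case (i) and $K=n^{3/C_0}$ in case (ii). Then the matrix is unchanged with probability $1-o(1)$, and Theorem \ref{main} applies.
\end{proof}

\section{Proof of approximate rotation invariance}\label{invar-sec}

\subsection{Heuristic discussion}

Resampling one entry of $M$ moves $y_i$ by a Euclidean distance of order one. With independent noise added to each coordinate, the effect of that entry would still be visible. But the displacement along $u_j$ is only about $1/|i-j|$, and noise whose covariance is adapted to this profile hides it much better. For such noise, one entry changes the likelihood of all $k$ vectors together by a relative amount of about $\sqrt\theta$. This is our expansion parameter.

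We use it to test the law of the noisy vectors against infinitesimal rotations. The gaussian terms cancel exactly. The remaining terms form a velocity field that is small in every coordinate, and we integrate this field along the heat flow on $SO(n)$. The tools are familiar: the cumulant expansion \cite{KKP}, Stein's method with small rotations \cite{CM}, and the bounding of transport distances along a heat flow \cite{OV}.

\subsection{Formal proof}

The \emph{weight} of a polynomial is the sum of the absolute values of its coefficients. Put $\omega_{ij}:=\langle\lambda_i-\lambda_j\rangle^{-1}$, so that $\sum_j\omega_{ij}\lesssim1$ for a spread list.

\begin{lemma}[Derivative bounds]\label{deriv}
Let $\Lambda$ be diagonal with spread entries, let $1\le r\le2\log n$, and let $\tau\ge1$. Suppose either that $f(x)=\langle x\rangle^{-1}$, or that $f$ is supported in $[-10,10]$ with $\|f\|_{C^m}\le\tau^m$ for $1\le m\le r$. Then the Taylor coefficient of $t^r$ in
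$$f\big(\Lambda+tD-E_i(\Lambda+tD)\big)_{jl}$$
is a homogeneous polynomial of degree $r$ in the entries of $D$, with weight at most $L^{O(r)}\tau^r\omega_{ij}\omega_{il}$. For $r=1$ it has the form
\begin{equation}\label{first}
a_{jl}\Big(D_{jl}-\delta_{jl}\sum_p\beta_pD_{pp}\Big),\qquad a_{jl}\lesssim\tau\omega_{ij}\omega_{il},
\end{equation}
where $\beta_p=\partial E_i/\partial\lambda_p$ is $O(1)$ and vanishes unless $|\lambda_p-\lambda_i|\le2$.
\end{lemma}

\begin{proof}
For $1\le m\le r$ and $|x_s|\le n^2$, the divided differences of $f$ satisfy
\begin{equation}\label{divdiff}
|f[x_0,\dots,x_m]|\le L^{O(m)}\tau^m\prod_s\langle x_s\rangle^{-1}.
\end{equation}
In the compactly supported case, a node $x_s\notin[-11,11]$ can be deleted if $f$ is replaced by $f(x)/(x-x_s)$. The mean value theorem handles the nodes that remain. In the other case we use
$$\langle x\rangle^{-1}=\frac2\pi\int_1^\infty\Im\frac1{x-\sqrt{-1}\,u}\,\frac{du}{\sqrt{u^2-1}}$$
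and the fact that $(x-z)^{-1}$ has divided differences $\pm\prod_s(x_s-z)^{-1}$. The integral loses a factor $O(\log n)$.

By the Daleckii--Krein formula, the term of order $m$ in $R$ of $f(\diag(x_j)+R)_{jl}$ is
\begin{equation}\label{DK}
\sum_{j_1,\dots,j_{m-1}}f[x_j,x_{j_1},\dots,x_{j_{m-1}},x_l]\,R_{jj_1}\cdots R_{j_{m-1}l}.
\end{equation}
Apply this to $\partial_tN_{\Lambda+tD}(E)=-\tr(D\chi'(E-\Lambda-tD))$. By \eqref{divdiff} and \eqref{sum}, the coefficient of $t^m$ in $N_{\Lambda+tD}(E)$ has weight $L^{O(m)}$ for $m\ge1$. By the chain rule the same holds for $E_i(\Lambda+tD)$, since only $E\in[\lambda_i,\lambda_i+1]$ contributes to its derivatives. In particular $\beta_p=\int\chi'(i-N_\Lambda(E))\chi'(E-\lambda_p)\,dE$. Now use \eqref{DK} with $x_j=\lambda_j-E_i(\Lambda)$ and $R=tD-(E_i(\Lambda+tD)-E_i(\Lambda))\Id$.
\end{proof}

For a tuple $\mathbf j=(j_1,\dots,j_r)$, write $y_{\mathbf j}(b):=y_{j_1}(b)\cdots y_{j_r}(b)$.

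\begin{lemma}[Cancellation along a row]\label{row}
With overwhelming probability,
$$\Big|n^{-1/2}\sum_b\xi_{ab}\,y_{\mathbf j}(b)\Big|\le L^{O(r)}$$
for all $a$ and all tuples $\mathbf j$ of length $1\le r\le2\log n$.
\end{lemma}

\begin{proof}
The term $b=a$ is harmless. Let $(\mu_l,v_l)$ be the eigenpairs of $A$ with row and column $a$ removed. They are independent of row $a$. By Lemma \ref{reg}, Hoeffding's inequality and a union bound, the claim holds with the $\sqrt n\,v_l$ in place of the $y_j$. Let $\alpha_{jl}=\sum_{b\ne a}v_l(b)u_j(b)$. The eigenvalue equation gives
$$(\lambda_j-\mu_l)\alpha_{jl}=y_j(a)\sum_{b\ne a}\xi_{ab}v_l(b)\lesssim1$$
with overwhelming probability. As $|\alpha_{jl}|\le1$, we get $\sum_l|\alpha_{jl}|\lesssim1$ from \eqref{sum}. It remains to expand each $y_{j_s}$ in the basis $(\sqrt n\,v_l)$.
\end{proof}

Let $\mathcal G$ be the event that the conclusions of Lemmas \ref{reg} and \ref{row} hold. Since $L\le1/\eps$, we record all losses as powers of $\eps$.

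We now define the noisy vectors. For integers $|s|\le5/\eps$, put
$$\psi_s(x):=\chi(x/\eps-s)-\chi(x/\eps-s-1),\qquad f_s(x):=\psi_s(x)+\eps^2\langle x\rangle^{-1}.$$
Given $M$, draw for each $i\in I$ and each $s$ a sample of $\lceil\eps^{-4}\rceil$ centered gaussian vectors with covariance $nf_s(A-E_i(A))$, all independently. Let $X=(X_\nu)$ be the matrix with these $k\eps^{-O(1)}$ columns. A column $\nu$ of type $(i,s)$ can be written as
\begin{equation}\label{coords}
X_\nu=\sum_pf_s(\lambda_p-E_i)^{1/2}\zeta_{\nu p}\,y_p,
\end{equation}
where $\zeta=(\zeta_{\nu p})$ is a standard gaussian vector.

\begin{proposition}\label{sample}
If $O$ is Haar distributed on $SO(n)$ and independent of $(M,X)$, then $\dd(X,OX)\le\eps^{-O(1)}\sqrt\theta$.
\end{proposition}

This implies Theorem \ref{invar}. Indeed, the bound is less than $\eps^3$ when $c$ is small. So we can couple $(A,X)$ with a copy $(A',X')$ of $(OAO^T,OX)$ such that $\|X-X'\|_\infty\le\eps^2$ with probability $1-O(\eps)$. The conditional law of $X'$ given $A'$ is obtained by the same recipe as that of $X$ given $A$. For a regular matrix,
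\begin{equation}\label{entry}
|h(x)|\le\langle x\rangle^{-1}\hbox{ for all }x\quad\Longrightarrow\quad n\|h(A-E)\|_\infty\lesssim1.
\end{equation}
Hence, with overwhelming probability, the entries of $X,X'$ are $\lesssim1$, and each sample covariance is entrywise within $L^{O(1)}\eps^2$ of $n\psi_s(A-E_i)$ or $n\psi_s(A'-E_i')$ respectively. This gives \eqref{match} for $\psi_s$, with $\eps^2$ on the right. Finally, a $1$-Lipschitz $f$ supported in $[-4,4]$ differs from $\sum_sf(s\eps)\psi_s$ by $O(\eps)$. There are $O(1/\eps)$ terms in this sum, and \eqref{entry} handles the difference.

It remains to prove Proposition \ref{sample}. Put $B_{bc}:=e_be_c^T+e_ce_b^T$, also when $b=c$, and let $\partial_{bc}$ be the derivative in $M$ along $B_{bc}$. Suppose that $A$ is regular. Replace $M$ by $M+tB_{bc}$ in the definition of $X$, but keep the coordinates \eqref{coords}. Then $\zeta$ has covariance $\Id+S_{bc}(t)$, with one diagonal block for each $\nu$. Let $\ell_{bc}(t)$ be the density of this law with respect to the law at $t=0$. Denote the coefficients of $t^r$ by $S_{bc}^{(r)}$ and $\ell_{bc}^{(r)}$.

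We apply Lemma \ref{deriv} with
\begin{equation}\label{Djl}
D_{jl}=n^{-1/2}\big(y_j(b)y_l(c)+y_l(b)y_j(c)\big),
\end{equation}
and use $f_s(x)\ge\eps^2\langle x\rangle^{-1}$. In a block of type $(i,s)$, the $(j,l)$ entry of $S_{bc}^{(r)}$ is then a linear combination of products $y_{\mathbf j}(b)y_{\mathbf l}(c)$, with $\mathbf j,\mathbf l$ of length $r$. The coefficients do not depend on $b,c$, and their total size is at most
\begin{equation}\label{weight}
\eps^{-O(r)}n^{-r/2}(\omega_{ij}\omega_{il})^{1/2}.
\end{equation}
The array \eqref{weight} has Frobenius norm at most $\eps^{-O(r)}n^{-r/2}$ on one block, and at most $\eps^{-O(r)}k^{1/2}n^{-r/2}\le\eps^{-O(r)}\theta^{r/2}$ on all blocks together.

For a tensor $T$ of order $d$, let $\mathcal H(T)$ be the Wick polynomial in $\zeta$ determined by $\E\,\mathcal H(T)e^{\langle u,\zeta\rangle-\|u\|^2/2}=\langle T,u^{\otimes d}\rangle$ for all $u$. Hypercontractivity \cite{Janson} gives
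\begin{equation}\label{hyper}
\|\mathcal H(T)\|_{L^p}\le(pd)^{d/2}\|T\|_F\qquad(p\ge2).
\end{equation}
For small $S$, the density $\ell$ of $N(0,\Id+S)$ with respect to $N(0,\Id)$ satisfies
\begin{equation}\label{wick}
\ell=\sum_{m\ge0}\frac{\mathcal H(S^{\otimes m})}{2^mm!},\qquad
\langle z,\zeta\rangle\ell=\sum_{m\ge0}\frac{\mathcal H((z+Sz)\otimes S^{\otimes m})}{2^mm!}.
\end{equation}
To check this, integrate against $e^{\langle u,\zeta\rangle-\|u\|^2/2}$. The first identity gives $e^{u^TSu/2}$ on both sides, and the second gives $\langle z+Sz,u\rangle e^{u^TSu/2}$. In particular,
\begin{equation}\label{ell}
\|\ell_{bc}^{(r)}\|_{L^2}\le\eps^{-O(r)}\theta^{r/2}\qquad(1\le r\le2\log n).
\end{equation}

We regard $\ell^{(r)}=(\ell_{bc}^{(r)})$ as a symmetric $n\times n$ matrix. The following estimate is the heart of the proof.

\begin{lemma}[The velocity is small]\label{key}
Fix $M\in\mathcal G$, and let $1\le r\le2\log n$ and $p=\log n$. Every entry of $n^{-1}[\ell^{(r)},M]X$ has $L^p$ norm at most $\eps^{-O(r)}\theta^{(r-1)/2}$. If $\ell^{(r)}$ is replaced by its diagonal part, the bound improves to $\eps^{-O(r)}\theta^{r/2}$.
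\end{lemma}

\begin{proof}
By \eqref{coords}, the $(a,\nu)$ entry is the difference of two sums of the form
$$\sum_{b,c}h_b\,\ell_{bc}^{(r)}\langle z_c,\zeta\rangle.$$
In the first, $h_b=\delta_{ab}$ and $\langle z_c,\zeta\rangle=n^{-1}(MX_\nu)(c)$. In the second, $h_b=n^{-1/2}\xi_{ab}$ and $\langle z_c,\zeta\rangle=n^{-1/2}X_\nu(c)$. In both cases $z_c$ is supported in the block $\nu$, of type $(i,s)$ say, and
\begin{equation}\label{hz}
|z_c(l)|\lesssim(\omega_{il}/n)^{1/2},\qquad\|h\|_1\lesssim\sqrt n,\qquad\Big|\sum_bh_by_{\mathbf j}(b)\Big|\le L^{O(r)}
\end{equation}
for all $\mathbf j$ of length $r$. By \eqref{hyper} and \eqref{wick}, it suffices to bound the Frobenius norms of the $O(2^r)$ tensors
$$T=\sum_{b,c}h_b\,(S_{bc}^{(r_0)}z_c)\otimes S_{bc}^{(r_1)}\otimes\dots\otimes S_{bc}^{(r_m)}.$$
Here $r_0\ge0$, the other $r_s$ are positive, $r_0+\dots+r_m=r$, and $S^{(0)}:=\Id$.

If only the terms $b=c$ are kept, the triangle inequality gives $\|T\|_F\le\eps^{-O(r)}k^{m/2}n^{-r/2}$. This proves the claim about the diagonal part.

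For the full sum, we first sum over $b$ in each coordinate of $T$, using \eqref{weight} and the last bound in \eqref{hz}. We then use the triangle inequality in $c$. The result is
$$\|T\|_F\le\eps^{-O(r)}n^{1/2}k^{m/2}n^{-r/2},$$
which suffices when $m\le r-1$.

Suppose finally that $m=r$, so that $r_0=0$ and $r_1=\dots=r_m=1$. By \eqref{first} and \eqref{Djl}, $S_{bc}^{(1)}$ is the image of the array $(y_j(b)y_l(c))_{j,l}$ under a linear map $\mathcal S$ that does not depend on $b,c$. This map satisfies
$$\|\mathcal S\alpha\|_F^2\le\sum_{j,l}\pi_{jl}\alpha_{jl}^2,\qquad\pi_{jl}:=\frac{\eps^{-O(1)}}n\sum_{i'\in I}\omega_{i'j}\omega_{i'l}.$$
In other words $\mathcal S^*\mathcal S\le\diag(\pi_{jl})$, and this inequality passes to tensor powers. The sums $\pi_l:=\sum_j\pi_{jl}$ obey
$$\max_l\pi_l\le\eps^{-O(1)}/n,\qquad\sum_l\pi_l\le\eps^{-O(1)}\theta.$$
The sums over $b$ and $c$ now separate, and \eqref{hz} gives
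$$\|T\|_F^2\le L^{O(r)}\sum_{\mathbf l}\pi_{l_1}\cdots\pi_{l_r}\Big\|\sum_cy_{\mathbf l}(c)z_c\Big\|^2.$$
Bound $\pi_{l_1}$ by its maximum. By Parseval's identity,
$$\sum_{l_1}\Big\|\sum_cy_{\mathbf l}(c)z_c\Big\|^2=n\sum_cy_{l_2}(c)^2\cdots y_{l_r}(c)^2\|z_c\|^2\le L^{O(r)}n.$$
Summing over $l_2,\dots,l_r$ gives $\|T\|_F^2\le\eps^{-O(r)}\theta^{r-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sample}]
Let $\Theta$ be one of the matrices $e_ae_{a'}^T-e_{a'}e_a^T$ with $a<a'$, and write $\nabla_\Theta\varphi(x):=\partial_t\varphi(e^{t\Theta}x)|_{t=0}$. Let $\varphi$ be smooth, with derivatives of polynomial growth and $|\varphi(x)|\le\|x\|_F$. Put $\Phi(M):=\E(\varphi(X)\mid M)$ and $F:=[\Theta,M]$. Conjugating $M$ by a rotation applies that rotation to the conditional law of $X$. Moreover $\tr(FM)=0$. Therefore
\begin{equation}\label{stein}
\E\nabla_\Theta\varphi(X)=\frac12\sum_{b,c}\E F_{bc}\big(\partial_{bc}\Phi-\xi_{bc}\Phi\big).
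\end{equation}
Since $\Theta$ has zero diagonal, $F_{bc}$ does not depend on $\xi_{bc}$.

Let $r_*=\lceil\log n\rceil$. If $|\xi|\le K$, the cumulants of $\xi$ satisfy $|\kappa_r|\le(rK)^r$, and
$$\E\xi h(\xi)=\sum_{r=0}^{r_*}\frac{\kappa_{r+1}}{r!}\E h^{(r)}(\xi)+O\Big(L^{O(r_*)}\sup_{[-K,K]}|h^{(r_*+1)}|\Big).$$
This is exact for polynomials of degree at most $r_*$, and follows in general from Taylor's theorem.

We apply this expansion in $\xi_{bc}$ on the event that $A$ is regular for every value of $\xi_{bc}$ in $[-K,K]$. That event is independent of $\xi_{bc}$ and contains $\mathcal G$. Its complement contributes negligibly to \eqref{stein}, because $\Phi$ and $\partial_{bc}\Phi$ are always bounded by $n^{O(1)}$. On the event we have $\partial_{bc}^r\Phi=r!\,\E(\varphi(X)\ell_{bc}^{(r)}\mid M)$. By \eqref{ell}, the remainder is at most $n^{O(1)}(\eps^{-O(1)}\sqrt\theta)^{r_*}$, which is negligible. Using \eqref{ell} again, we may shrink the event to $\mathcal G$.

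The terms with $r=0$ vanish, and those with $r=1$ cancel off the diagonal. Up to a negligible error we obtain
$$\E\nabla_\Theta\varphi(X)=\tfrac12\E1_{\mathcal G}\tr(F\Omega)\varphi(X)=\E1_{\mathcal G}[\Omega,M]_{aa'}\varphi(X),$$
where
$$\Omega=-\sum_{r=2}^{r_*}\kappa_{r+1}(\xi_{12})\ell^{(r)}+\sum_{r=1}^{r_*}\kappa_r'\diag(\ell^{(r)})$$
for some constants $|\kappa_r'|\le L^{O(r)}$. Put $V:=1_{\mathcal G}n^{-1}[\Omega,M]X$. Lemma \ref{key} gives
\begin{equation}\label{vel}
\E\|V\|_\infty\le\eps^{-O(1)}\sqrt\theta.
\end{equation}

Let $O_t$ be the Brownian motion on $SO(n)$ with generator $n^{-1}\sum_\Theta\nabla_\Theta^2$, started at $\Id$ and independent of $(M,X)$. For a test function $\phi$, put $\phi_t(x):=\E\phi(O_tx)$. Apply the last identity to $\varphi=\nabla_\Theta\phi_t$ and sum over $\Theta$. Up to a negligible error,
$$\partial_t\E\phi_t(X)=\E\langle V,\nabla\phi_t(X)\rangle=\E\langle O_tV,\nabla\phi(O_tX)\rangle.$$
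For a fixed vector $w$, each coordinate of $O_tw$ has drift $-(1-1/n)$ times itself. Its quadratic variation grows at rate at most $2\|w\|^2/n\le2\|w\|_\infty^2$. So it is subgaussian with parameter $O(\|w\|_\infty)$, uniformly in $t$. Thus $\E\|O_tV\|_\infty\lesssim\E\|V\|_\infty$, and \eqref{vel} gives $|\partial_t\E\phi_t(X)|\le\eps^{-O(1)}\sqrt\theta$.

In the metric for which the $\Theta$ are orthonormal, $SO(n)$ has Ricci curvature $(n-2)/2$. Our flow therefore contracts the $1$-Wasserstein distance by the factor $e^{-t(n-2)/2n}$ \cite{RS}. At time $t=100\log n$, the law of $O_t$ is within $n^{-10}$ of Haar measure. Integrating up to this time proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{smooth}}\label{smooth-sec}

Many of the $k$ eigenvalues will have a neighbour at a distance far below $\eps$. Adding $gW$ rotates the corresponding eigenvectors by a large angle, and we must show that their law hardly changes. We do so by imitating the gaussian perturbation with a resampling of entries, which preserves the law of $A$. Resampling was used as a discrete analogue of Dyson's motion for eigenvalues in \cite{JS}.

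At scale $g$ we resample about $ng^2$ entries, and we need only about $kg^2$ close pairs to be present. This requires level repulsion with the correct exponent. The linear bound of \cite{NTV} for discrete entries is not enough. We derive what we need from an integration by parts, which is a form of the loop equations (compare \cite{BH}).

\begin{proposition}[Gap bound]\label{gap}
For $1\le i<n$ and $\gamma\ge n^{-1/2}$, one has $\P(\lambda_{i+1}-\lambda_i\le\gamma)\lesssim\gamma^2$.
\end{proposition}

\begin{proof}
Let $\gamma_0=L^Cn^{-1/2}$ with $C$ large. Let $Q$ be the supremum of $\gamma^{-2}\P(\lambda_{i+1}-\lambda_i\le\gamma)$ over all $i$ and all $\gamma_0\le\gamma\le1$. It suffices to show that $Q\lesssim1$.

Fix such $i,\gamma$, and a smooth cutoff $0\le w\le1$ that is supported in $[-3,3]$ and equals one on $[-2,2]$. Put
$$h(x)=\frac x{x^2+\gamma^2},\qquad a_j=w(\lambda_j-E_i),\qquad V_j=a_j\sum_la_lh(\lambda_j-\lambda_l).$$
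We will integrate by parts along the vector field $V(A):=\sum_jV_ju_ju_j^T$. With $J\lesssim1$ as given by Lemma \ref{reg}, define
$$\rho:=\gamma+\min\Big(1,\min_{|j-i|\le10J}(\lambda_{j+1}-\lambda_j)\Big).$$
By a union bound and a dyadic decomposition, $\E\rho^{-2}\lesssim1+Q$.

We first show that, for regular $A$,
\begin{equation}\label{Vder}
|\partial_{bc}^rV_{bc}|\lesssim n^{-1-r/2}\rho^{-1-r}\qquad(r=1,2).
\end{equation}
Multiply $h$ by a compactly supported cutoff equal to one on $[-6,6]$. If $\rho>2\gamma$, multiply it also by a cutoff that vanishes for $|x|\le\rho/8$ and equals one for $|x|\ge\rho/4$. This does not change $V$ near $A$. The new function $\tilde h$ satisfies $\tilde h^{(m)}(x)=O_m((|x|+\rho)^{-1-m})$. Hence $\tilde h(x)=\int\hat h(\sigma)e^{\sqrt{-1}\sigma x}d\sigma$ with $\hat h(\sigma)\lesssim\langle\rho\sigma\rangle^{-4}$. Writing $w_\sigma(x)=w(x)e^{\sqrt{-1}\sigma x}$, we have
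$$V=\int\hat h(\sigma)\,w_\sigma(A-E_i)\,\tr w_{-\sigma}(A-E_i)\,d\sigma.$$
Now \eqref{Vder} follows from \eqref{Djl} and Lemma \ref{deriv} with $\tau=O(\langle\sigma\rangle)$. The same formula shows that $V$ is smooth everywhere, with first and second derivatives of size $n^{O(1)}$.

On the event of Lemma \ref{reg}, changing one entry moves the eigenvalues by $\lesssim n^{-1/2}$, and so changes $\rho$ by a bounded factor. By Taylor's theorem and \eqref{Vder}, the quantity $\E(\partial_{bc}V_{bc}-\xi_{bc}V_{bc})$ is $\lesssim n^{-2}\E\rho^{-3}$ for $b\ne c$, and $\lesssim n^{-3/2}\E\rho^{-2}$ for $b=c$. Also $\sum_{b,c}\xi_{bc}V_{bc}=n^{-1/2}\sum_j\lambda_jV_j\lesssim\sqrt n/\rho$. So the divergence $\operatorname{div}V=\frac1{2\sqrt n}\sum_{b,c}\partial_{bc}V_{bc}$ with respect to $A$ satisfies
\begin{equation}\label{divup}
\E\operatorname{div}V\lesssim\E\rho^{-1}+n^{-1/2}\E\rho^{-3}.
\end{equation}

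We next bound the divergence from below. By continuity we may assume that the spectrum is simple. Then
\begin{align*}
\operatorname{div}V&=\sum_j\frac{\partial V_j}{\partial\lambda_j}+\sum_{j\ne p}\frac{V_j}{\lambda_j-\lambda_p}\\
&=\sum_{j\ne l}\frac{2\gamma^2a_ja_l}{((\lambda_j-\lambda_l)^2+\gamma^2)^2}+\sum_{j,l,p\ \rm distinct}\frac{a_ja_lh(\lambda_j-\lambda_l)}{\lambda_j-\lambda_p}+O\Big(\frac{L^{O(1)}}\rho\Big).
\end{align*}
The first sum on the last line is at least $\gamma^{-2}$ when $\lambda_{i+1}-\lambda_i\le\gamma$. For the second, consider three eigenvalues in increasing order, with successive differences $s,t$ and cutoff values $a,a',a''$. The function $q(x)=xh(x)$ is increasing for $x>0$. The six terms belonging to this triple add up to
\begin{multline*}
\frac a{s+t}\cdot\frac{a''q(s+t)-a'q(s)}t+\frac{a''}{s+t}\cdot\frac{aq(s+t)-a'q(t)}s\\
\ge-ah(s)\frac{|a''-a'|}t-a''h(t)\frac{|a-a'|}s.
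\end{multline*}
The first term on the right is $O(\rho^{-1}\langle t\rangle^{-1})$, and it vanishes unless the two lower eigenvalues are within $3$ of $E_i$. The second term is symmetric. By \eqref{sum}, the sum over all triples is at least $-L^{O(1)}/\rho$.

Combining this with \eqref{divup} and $\rho\ge\gamma_0$, we find
$$Q\lesssim(1+Q)^{1/2}+\frac{1+Q}{\sqrt n\,\gamma_0},$$
where the implied exponent does not depend on $C$. For large $C$ this gives $Q\lesssim1$.
\end{proof}

We also need a central limit theorem in the metric $\dd$. Its proof adapts the smoothing arguments of \cite{LNP,Bonis}.

\begin{lemma}\label{clt}
Let $V=\sum_e\eta_ev_e\in\R^d$, where $d$ and the number of terms are at most $n^2$. Suppose that the $v_e$ are deterministic, the $\eta_e$ are independent and centered, and $\|\eta_ev_e\|\le\beta$. Suppose also that the covariance $\Gamma$ of $V$ has norm $\lesssim1$. If $V'$ has law $N(0,\Gamma')$ and each row of $\Gamma-\Gamma'$ has length at most $\beta$, then $\dd(V,V')\lesssim\beta^{1/3}$.
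\end{lemma}

\begin{proof}
We may assume that $\sigma:=\beta^{1/3}\le1/\log n$. Take $V,V'$ and two standard gaussian vectors $G,G'$, all independent. Put
$$V_s=\sqrt s\,V+\sqrt{1-s}\,V'+\sigma(G+G').$$
Let $\eta_e'$ be an independent copy of $\eta_e$, let $r$ be uniform on $[0,1]$, and put $h_e=\sqrt s\,(r\eta_e'-\eta_e)v_e$. For a test function $\phi$, the fundamental theorem of calculus and gaussian integration by parts give
$$2\partial_s\E\phi(V_s)=\sum_e\E\,\eta_e'^2\,v_e^T\nabla^2\phi(V_s+h_e)v_e-\E\langle\Gamma',\nabla^2\phi(V_s)\rangle.$$
The shift $h_e$ can be absorbed into $G$, at the price of the factor $\ell_e=\exp(\langle h_e,G\rangle/\sigma-\|h_e\|^2/2\sigma^2)$. The right side then becomes $\E\langle T,\nabla^2\phi(V_s)\rangle$, where
$$T=\sum_e\E(\eta_e'^2\ell_e\mid G)\,v_ev_e^T-\Gamma'.$$
Let $\delta(G)$ be the supremum of $|\ell_e-1|$ over $e$ and over all possible values of $h_e$. Then $\E\delta(G)\lesssim\beta/\sigma$. Since each $v_ev_e^T$ is positive semidefinite, the sum in $T$ lies between $(1-\delta(G))\Gamma$ and $(1+\delta(G))\Gamma$. So the rows of $T$ have length $\lesssim\delta(G)+\beta$. Integrating by parts in $G'$, we obtain
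$$|2\partial_s\E\phi(V_s)|=\sigma^{-1}|\E\langle TG',\nabla\phi(V_s)\rangle|\le\sigma^{-1}\E\|TG'\|_\infty\lesssim\beta/\sigma^2=\sigma.$$
Removing $\sigma(G+G')$ at the two endpoints also costs $\lesssim\sigma$.
\end{proof}

We now prove Theorem \ref{smooth}. First take $g=n^{-1/2}$. By Proposition \ref{gap}, all gaps adjacent to indices in $I$ exceed $g/\eps$, except with probability $\lesssim\theta/\eps^2\le\eps$. When they do, Lemma \ref{pert} in the eigenbasis of $A$ gives $\sum_{l\ne i}|v_i(l)|\lesssim\eps$ for $i\in I$. Hence $\dd(Y_I(A),Y_I(A+gW))\lesssim\eps$ for this $g$.

Next let $n^{-1/2}\le g\le\eps$ and $p=g^2/2n$. We claim that
\begin{equation}\label{step}
\dd\Big(Y_I(A+gW),\,Y_I\big(A+\tfrac{\sqrt2}{1-p}\,gW\big)\Big)\lesssim\eps.
\end{equation}
The theorem follows by applying this $O(\log n)$ times.

Resample each $\xi_{bc}$ with $b\le c$ independently with probability $p$. This turns $A$ into a matrix with the same law, which we write as $(1-p)A+g\eta$. Given $A$, the entries $\eta_{bc}$ with $b\le c$ are independent and centered, and
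$$|\eta_{bc}|\lesssim\sqrt n/g,\qquad\E(\eta_{bc}^2\mid A)=\tfrac12\big(\E\xi_{bc}^2+(1-p)\xi_{bc}^2\big)=:\E W_{bc}^2+\Delta_{bc}.$$
With overwhelming probability $A$ is regular and $\|\Delta\|\lesssim\sqrt n$. Fix such an $A=U\Lambda U^T$. By Bernstein's inequality and $g\ge n^{-1/2}$, we have $\|U^T\eta U\|_\infty\lesssim1$ with overwhelming probability.

For $i\in I$ let $\mathcal N_i=\{j:|\lambda_j-\lambda_i|\le g/\eps\}$. Let $\mathcal P$ be the set of pairs $j\le l$ that lie in a common $\mathcal N_i$ with $|\mathcal N_i|\ge2$, and put $d=|\mathcal P|$. By Proposition \ref{gap}, $\E d\lesssim kg^2/\eps^2$.

The restriction of $U^T\eta U$ to $\mathcal P$ has the form $\sum_{b\le c}\eta_{bc}v_{bc}$, with $\|v_{bc}\|\lesssim\sqrt d/n$. Replacing $\eta$ by a GOE matrix gives a gaussian vector whose covariance $\Gamma'$ has norm at most $2$. Since the $\eta_{bc}$ have variances $\lesssim1$, the original covariance $\Gamma$ has norm $\lesssim1$. Each entry of $\Gamma-\Gamma'$ is a sum of $O(1)$ bilinear forms in $\Delta$ or its diagonal part. These are evaluated on vectors $(u_j(b)u_l(b))_b$, which have length $\lesssim n^{-1/2}$. So each such entry is $\lesssim n^{-1/2}$. Lemma \ref{clt} therefore applies with $\beta\lesssim(d/ng^2)^{1/2}$, and $\E\beta^2\lesssim\theta/\eps^2\le\eps^6$.

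We may thus couple $U^T\eta U$ with a matrix $W'$ that is GOE given $A$, in such a way that $D:=U^T\eta U-W'$ satisfies
$$\E\min\Big(1,\max_{(j,l)\in\mathcal P}|D_{jl}|\Big)\lesssim\eps.$$
Apply Lemma \ref{stab} along the segment from $(1-p)\Lambda+gW'$ to $(1-p)\Lambda+gU^T\eta U$, whose direction is $gD$. Consider the sum in \eqref{stab-eq}. The terms with both indices in $\mathcal N_i$ vanish if $\mathcal N_i=\{i\}$, and otherwise contribute $\lesssim\max_{\mathcal P}|D_{jl}|$. By \eqref{sum} and $\|D\|_\infty\lesssim1$, the remaining terms contribute
$$\lesssim g^2\sum_{j\notin\mathcal N_i}d_{ij}^{-1}\sum_ld_{il}^{-1}\lesssim\eps.$$
Averaging over $A,\eta,W'$, we see that $Y_I(A+gW)$ is within distance $\lesssim\eps$ of $Y_I((1-p)A+gW'+gW)$. This is \eqref{step}. \qed

\section{Proof of Theorem \ref{ms}}\label{ms-sec}

For part (i) we show that a noisy version of $Y_I(M)$ has density at most $e^{o(nk)}$ with respect to gaussian measure. Entropy bounds were used by Backhausz and Szegedy \cite{BS} to prove gaussianity for almost eigenvectors of random regular graphs. We use the following published results.
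\begin{itemize}
\item Talagrand's inequality \cite{Tal}: a law of relative entropy $h$ with respect to standard gaussian measure can be coupled to that measure with mean square distance at most $2h$.
\item The geometric Brascamp--Lieb inequality \cite{Ball}, applied to small ball probabilities as in \cite{RV}: if $G$ is standard gaussian, $\sum_ew_ew_e^T\le\Id$, $c_e=\|w_e\|^2>0$ and $f_e\ge0$, then
$$\E\prod_ef_e(\langle w_e,G\rangle)\le\prod_e\big(\E f_e(\langle w_e,G\rangle)^{1/c_e}\big)^{c_e}.$$
\item The bound of Bandeira and van Handel \cite{BvH}: if an $n\times n$ matrix has independent centered entries bounded by $\Delta$, and the variances in each row and column sum to at most $\sigma^2$, then its expected norm is $O(\sigma+\Delta\sqrt{\log n})$.
\end{itemize}

Assume for now that $\theta=k/n\to0$. For a fixed $\tau>0$, let $T^\flat$ be the matrix obtained from $T$ by clipping each entry to $[-\tau,\tau]$.

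\begin{lemma}\label{clip}
Let $\mathcal T$ consist of the $n\times n$ matrices of rank at most $k$ and norm $O(\sqrt n)$ whose rows and columns have squared length $O(\sqrt\theta\,n)$, with fixed implied constants. With probability $1-o(1)$,
$$\sup_{T\in\mathcal T}|\langle M,T-T^\flat\rangle|=o(nk).$$
\end{lemma}

\begin{proof}
Let $N=T-T^\flat$. It has $O(nk)$ nonzero entries, and $|N_{bc}|\le T_{bc}^2/\tau$. Round its entries independently and without bias to adjacent multiples of $\Delta=\theta^{-1/4}$. Each error has variance at most $\Delta|N_{bc}|$. By \cite{BvH} and Markov's inequality, some outcome $\tilde N$ satisfies
$$\|\tilde N-N\|=O(\theta^{1/8}\sqrt n),\qquad\|\tilde N\|_1=O(nk).$$
Here we used $\theta\ge1/n$. The number of possible $\tilde N$ is $\exp(O(nk\,\theta^{1/4}\log\frac1\theta))=e^{o(nk)}$.

Choose one representative $N$ for each $\tilde N$ that occurs. By subgaussian concentration and a union bound, $\langle M,N\rangle=o(nk)$ for all representatives, with probability $1-o(1)$.

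Now suppose that $T_1,T_2$ give the same $\tilde N$. The map $t\mapsto t-t^\flat$ is nondecreasing and $1$-Lipschitz, and $T_1-T_2$ has trace norm $O(k\sqrt n)$. Hence
$$\|N_1-N_2\|_F^2\le\langle N_1-N_2,T_1-T_2\rangle=O(\theta^{1/8}nk).$$
With probability $1-o(1)$ we have $\sum\xi_{bc}^{32}=O(n^2)$. By H\"older's inequality, any $O(nk)$ entries of $M$ then have Euclidean norm $O(\theta^{-1/32}\sqrt{nk})$. Thus $\langle M,N_1-N_2\rangle=O(\theta^{1/32}nk)$.
\end{proof}

Let $H=M/\sqrt n$, and let $\gamma_j$ be the $j/n$ quantile of the semicircle law $\rho_{sc}$. By Wigner's theorem and the convergence of the extreme eigenvalues, $\max_j|\lambda_j(H)-\gamma_j|\to0$ in probability. Write $Y=Y_I(M)$, $\Gamma=\diag(\gamma_i)_{i\in I}$ and $\mathcal E=n\sum_{i\in I}\gamma_i^2$.

\begin{proof}[Proof of (i)]
Fix a small $\eta>0$, put $\delta=\eta^2$, and choose $\tau$ small depending on $\eta$. The constants in $O(\cdot)$ below do not depend on $\eta$ or $\tau$. With independent standard gaussian vectors $\zeta_i$, let $X$ have columns
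$$X_i=y_i+\delta\big((H-\gamma_i)^2+\eta^2\big)^{-1/2}\zeta_i\qquad(i\in I).$$
Let $q(\cdot\mid M,Y)$ be its conditional density. With probability $1-o(1)$,
\begin{gather}
\|X-Y\|=O(\eta\sqrt n),\qquad\|HX-X\Gamma\|_F^2\le(1+\eta)\delta^2nk,\label{a}\\
\log q(X\mid M,Y)\le-\frac{nk}2\log(2\pi e\delta^2)+\frac{\mathcal E}4-\frac{nk}2+O(\eta nk).\label{b}
\end{gather}
The first bound follows from a net argument, and the second from the law of large numbers. For the third we also use
$$\int\log|x-E-\sqrt{-1}\,\eta|\,d\rho_{sc}(x)\le\frac{E^2}4-\frac12+\eta\qquad(|E|\le2).$$

Call a row of $X$ \emph{heavy} if its squared length exceeds $\sqrt\theta\,n$, and \emph{light} otherwise. There are $o(n)$ heavy rows. By Corollary \ref{cor} with $k=1$, the largest $o(n)$ coordinates of $y_i$ have expected squared mass $o(n)$, uniformly in $i$. The same is true of the gaussian noise. So with probability $1-o(1)$, the matrix $X'$ obtained by zeroing the heavy rows satisfies
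\begin{equation}\label{c}
\|X-X'\|_F^2=o(nk).
\end{equation}
Put $T=n^{-1/2}X'\Gamma X'^T$. It belongs to $\mathcal T$. It differs from $n^{-1/2}Y\Gamma Y^T$ by a matrix of rank at most $2k$ and Frobenius norm $O(\eta\sqrt{nk})$. By Lemma \ref{clip}, with probability $1-o(1)$,
\begin{equation}\label{d}
\|T^\flat\|_F^2\le\mathcal E+O(\eta nk),\qquad\langle M,T^\flat\rangle\ge\mathcal E-O(\eta nk).
\end{equation}
Write the polar decomposition $X=\sqrt n\,QR$, and put $P=QQ^T$ and $P^\perp=\Id-P$. By \eqref{a}, $\|R-\Id\|=O(\eta)$. Since $P^\perp MQ=P^\perp(HX-X\Gamma)R^{-1}$, we get
\begin{equation}\label{e}
\|P^\perp MQ\|_F^2\le(1+O(\eta))\delta^2nk.
\end{equation}

Let $\mathcal A$ be the event that \eqref{a}--\eqref{e} hold. Fix a value $x$ taken by $X$ on $\mathcal A$; this fixes $T$ and $Q$. The density at $x$ of the measure $\P(X\in\cdot\,,\mathcal A)$ is at most the exponential of the right side of \eqref{b}, multiplied by the probability $p_x$ that $M$ satisfies \eqref{d} and \eqref{e} for these fixed $T,Q$. Let $G$ be a standard gaussian $n\times k$ matrix. By Markov's inequality and the formula for the gaussian characteristic function,
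$$p_x\le e^{nk/2-\mathcal E/2+O(\eta nk)}\,\E\exp\Big(\tfrac12\langle M,T^\flat\rangle+\sqrt{-1}\,\delta^{-1}\langle G,P^\perp MQ\rangle\Big).$$

We take the expectation over $M$ first. For small complex $z$, we have $\log\E e^{z\xi_{12}}=z^2/2+O(|z|^3)$. So if $\tau$ is small and $|s|\le\tau$,
$$|\E e^{(s+\sqrt{-1}\,t)\xi_{12}}|\le e^{(1+\eta)s^2/2}F(t),$$
where $F(t)=e^{-(1-\eta)t^2/2}$ for $|t|\le\tau$ and $F(t)=1$ otherwise. The diagonal entries contribute a factor of modulus at most $e^{O(\tau^2n)}$. With $w_{bc}=P^\perp B_{bc}Q$, we obtain
$$p_x\le e^{nk/2-\mathcal E/4+O(\eta nk)}\,\E\prod_{b<c\ \rm light}F(\langle G,w_{bc}\rangle/\delta).$$

If $N=P^\perp GQ^T$, then $N^2=0$, and so
$$\sum_{b<c}\langle G,w_{bc}\rangle^2\le\tfrac12\|N+N^T\|_F^2=\|N\|_F^2\le\|G\|_F^2.$$
Thus the Brascamp--Lieb inequality applies, with exponents
$$c_{bc}=\|w_{bc}\|_F^2=P^\perp_{bb}P_{cc}+P^\perp_{cc}P_{bb}-2P_{bc}^2.$$
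For light $b,c$ these are $O(\sqrt\theta)$, and by \eqref{c} they sum to $(1-o(1))nk$. For each nonzero one,
$$\E F(\langle G,w_{bc}\rangle/\delta)^{1/c_{bc}}\le\delta(1-\eta)^{-1/2}+o(1).$$
It follows that $p_x\le\delta^{nk}e^{nk/2-\mathcal E/4+O(\eta nk)}$.

Combining this with \eqref{b}, we find that the density at $x$ is at most $(2\pi e)^{-nk/2}e^{O(\eta nk)}$. Since $\|x\|_F^2=(1+O(\eta))nk$, this is at most $e^{O(\eta nk)}$ times the standard gaussian density. By Talagrand's inequality, the law of $X$ given $\mathcal A$ can be coupled to $Z$ with mean square distance $O(\eta nk)$. By \eqref{a}, the same holds for $Y$ given $\mathcal A$. Removing the conditioning costs $o(nk)$, because $\|Y\|_F^2=nk$. As $\eta$ was arbitrary, (i) follows.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose a smooth nonzero $f\ge0$, supported in $(-2,0)$ and strictly to the left of the $\alpha$ quantile of $\rho_{sc}$. Put $T(Y)=n^{-1/2}Y\diag(f(\gamma_i))_{i\in I}Y^T$. Then
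$$\E\|T(Y_I(M))-\sqrt n\,f(H)\|_F^2=o(n^2),$$
and likewise for $W$. Also $\|T(Y)-T(Y')\|_F=O(\|Y-Y'\|_F)$ whenever $\|Y\|,\|Y'\|\le\sqrt n$.

Suppose that (ii) fails along a subsequence. All off-diagonal entries of $f(H)$ have the same law. So along that subsequence, the $2$-Wasserstein distance between $\sqrt n\,f(H)_{12}$ and its GOE counterpart tends to zero.

By the theorem of Pizzo, Renfrew and Soshnikov \cite{PRS}, which applies to smooth compactly supported $f$ and entries with finite fourth moment, $\sqrt n\,(f(H)_{12}-\E f(H)_{12})$ converges in law to $a\xi_{12}$ plus an independent centered gaussian. Here $a=\int xf(x)\,d\rho_{sc}(x)$, which is nonzero. This limit is gaussian for the GOE. By Cram\'er's decomposition theorem it is not gaussian for $M$, a contradiction.
\end{proof}

\end{document}
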